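# Wahl's conjecture holds exactly in characteristics other than 2 and 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gaussian map of two ample line bundles on a flag variety $G/P$ is surjective in every characteristic other than 2 and 3, and on $G/B$ in every characteristic. We give counterexamples in characteristics 2 and 3. These also disprove the Frobenius splitting conjecture of Lakshmibai, Mehta and Parameswaran.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p\ge0$. Let $X=G/P$, with $G$ semisimple and $P$ a reduced parabolic subgroup, and let $\mathcal I$ be the ideal of the diagonal in $X\times X$. For line bundles $\mathcal L,\mathcal M$ on $X$, the *Gaussian map* is
$$\mathcal G:H^0(X\times X,\mathcal I\otimes(\mathcal L\boxtimes\mathcal M))\longrightarrow H^0(X,\Omega^1_X\otimes\mathcal L\otimes\mathcal M).$$
Wahl [W] conjectured, over $\mathbb C$, that $\mathcal G$ is surjective when $\mathcal L$ and $\mathcal M$ are ample. Kumar [K] proved this.

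Lakshmibai, Mehta and Parameswaran [LMP] took up the conjecture for $p>0$. They also conjectured that the blow-up of $X\times X$ along the diagonal is Frobenius split compatibly with the exceptional divisor. This *LMP conjecture* implies Wahl's conjecture for $X$, for every $p>0$ [LT, Theorem 6.1].

**Previous results for $p>0$.** Both conjectures are known for:

- Grassmannians [MP];
- symplectic and orthogonal Grassmannians, and all minuscule and cominuscule varieties, for odd $p$ [LRS, BL, P];
- all $G/P$ of type $A$ (Lauritzen–Thomsen [LT]) and of type $C$ (Thomsen [T]);
- type $G_2$ for $p\ge11$ (Hague [H], who also reports unpublished work of Thomsen on $G_2$).

To my knowledge, Wahl's conjecture was open for general $G/P$ in types $B,D,E,F$.

**New results.** Simple roots are numbered as in Bourbaki, and $P_i$ is the maximal parabolic subgroup omitting $\alpha_i$.

**Theorem A.** *The map $\mathcal G$ is surjective for all ample $\mathcal L,\mathcal M$ on $G/P$ in each of the following cases:*

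1. *$p\notin\{2,3\}$, with $G$ and $P$ arbitrary;*
2. *$P$ is a Borel subgroup, with $p$ arbitrary;*
3. *$G$ is classical and $p=3$.*

**Theorem B.** *For $\mathcal L=\mathcal M=\mathcal O(1)$, the map $\mathcal G$ is not surjective on $E_8/P_7$ when $p=3$, nor on $E_7/P_2$ when $p=2$.*

The LMP property descends from $G/B$ to $G/P$ [LMP, Proposition 2.3], so we obtain:

**Corollary C.** *The LMP conjecture is false for $E_8/P_7$ and $E_8/B$ when $p=3$, and for $E_7/P_2$ and $E_7/B$ when $p=2$.*

We do not decide the LMP conjecture for $p\ge5$, and we do not list all counterexamples for $p=2,3$.

**Method.** Our method resembles that of Bao and Song [BS] for orbit closures of a symmetric subgroup on a flag variety. They identify the sections vanishing on an orbit with the annihilator of an explicitly generated submodule [BS, §6.3]. They construct the maps they need from integral presentations of Weyl modules, by exhibiting one vector that satisfies the divided-power relations [BS, §4.4].

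The diagonal is the closed orbit for the quasi-split pair $(G\times G,G)$. We work with its first infinitesimal neighbourhood, which is non-reduced and so cannot be Frobenius split. Splitting is then needed only for reduced orbit closures, where for this pair it is classical.

The use of tensor product components of weight $\lambda+\mu-\beta$ is due to Kumar [K]. The dual description of vanishing along the diagonal appears in [K, H]. Testing surjectivity on highest weight vectors is a device of Donkin and Grosshans.

## 2. Conventions and quoted results

Take $G$ simply connected, with root system $R$, Weyl group $W$ and highest root $\theta$ (when $G$ is simple). As in [J], $B$ corresponds to the negative roots and $U^+$ to the positive roots. Let $e_\beta$, $f_\beta=e_{-\beta}$, $h_\beta$ be Chevalley elements of $\mathfrak g$, and put $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. A *maximal vector* is a nonzero $U^+$-fixed weight vector.

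For dominant $\eta$, let $\nabla(\eta)=\operatorname{ind}_B^G\eta$, and let $\Delta(\eta)$ be the Weyl module. Both have character $\chi(\eta)$ and a highest weight vector $v_\eta$. The module $\nabla(\eta)$ has simple socle and only scalar endomorphisms, and its maximal vectors are the multiples of $v_\eta$. Evaluation at the base point is the functional $\mathrm{ev}$ dual to $v_\eta$.

Let $L$ be the Levi subgroup of $P\supset B$, and let $\mathcal E(\eta)$ be the bundle on $G/P$ with fibre $\nabla_L(\eta)$.

**(F1)** If $\eta$ is dominant, then $H^0(\mathcal E(\eta))=\nabla(\eta)$ and the higher cohomology vanishes. If $\eta$ is $L$-dominant and some $\eta_i=-1$, all cohomology vanishes [J, II.4–5].

**(F2)** For dominant $\eta,\eta'$, the map $\nabla(\eta)\otimes\nabla(\eta')\to H^0(\mathcal E(\eta)\otimes\mathcal E(\eta'))$ is onto. It is restriction to the compatibly split $G$-orbit closure $G/B\times_{G/P}G/B$ [BK, Theorem 3.1.2]. In particular, multiplication onto $\nabla(\eta+\eta')$ is surjective.

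**(F3)** Modules with a good filtration (one with factors $\nabla(\eta)$) are closed under tensor products, direct summands and restriction to Levi subgroups [M]. In such a module the $U^+$-invariants of weight $\eta$ have dimension equal to the multiplicity of $\nabla(\eta)$. Also $\operatorname{Ext}^1(\nabla(\eta),\nabla(\eta'))=0$ unless $\eta'<\eta$ [J, II.4]. The dual statements hold for Weyl filtrations.

**(F4)** As a module over $\operatorname{Dist}(U^+)$, $\nabla(\lambda)^*$ has the generator $\mathrm{ev}$ and the defining relations $e_i^{(r)}\mathrm{ev}=0$ for $r>\lambda_i$ [Lu, §23.3], [BS, §4.4].

We also use the following elementary observation.

**(F5)** Let $z\in M\otimes M'$ be a maximal vector. If $\gamma$ is maximal among the weights for which $z$ has a nonzero component in $M\otimes M'_\gamma$, then that component lies in $M\otimes(M')^{U^+}$.

By Künneth and (F2), it suffices to prove Theorem A for simple $G$.

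## 3. Reduction to one vector for each root

Let $J$ index the simple roots outside $L$. Let $\mathcal L,\mathcal M$ have weights $\lambda,\mu$, so that $\lambda_i,\mu_i\ge1$ for $i\in J$ and $\lambda_i=\mu_i=0$ otherwise. Put
$$\nu=\lambda+\mu,\qquad A=\nabla(\lambda)\otimes\nabla(\mu),\qquad \Gamma=H^0(\Omega^1_X\otimes\mathcal L\otimes\mathcal M).$$

The cotangent space $N$ at the base point $x$ has a basis $x_\beta$ dual to the $e_\beta$, for $\beta\in R^+\setminus R_L$. If $t\in A$ vanishes on the diagonal, then
$$\langle\mathcal G(t)(x),e_\beta\rangle=\pm\,\mathrm{ev}\big(e_\beta\,(\mathrm{ev}\otimes1)t\big).\tag{1}$$
Thus the sections vanishing to second order on the diagonal form the annihilator of the submodule generated by $\mathrm{ev}\otimes\mathrm{ev}$ and the vectors $\mathrm{ev}\otimes e_\beta\mathrm{ev}$.

View $\Gamma$ as the space of $P$-equivariant functions $G\to N\otimes k_\nu$. Let $N^n$ be the $B$-submodule spanned by the $x_\beta$ with $\operatorname{ht}\beta\ge n$, and let $\Gamma^n\subset\Gamma$ consist of the functions with values in $N^n\otimes k_\nu$. Call $\beta\in R^+\setminus R_L$ *relevant* if $\nu-\beta$ is dominant and $\beta-\alpha_i\notin R$ for all $i\notin J$.

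**Lemma 3.1.** *Taking coefficients embeds $\Gamma^n/\Gamma^{n+1}$ in $\bigoplus\nabla(\nu-\beta)$, where the sum is over the relevant roots of height $n$.*

*Proof.* Let $s\in\Gamma^n$ and $\operatorname{ht}\beta=n$. The $x_\beta$-coefficient of $s$ lies in $\operatorname{ind}_B^G(\nu-\beta)$. Suppose it is nonzero. Then $\nu-\beta$ is dominant.

The values of $s$ span a $P$-submodule of $N^n$ containing $x_\beta$. Hence $e_i^{(r)}x_\beta=0$ for $i\notin J$ and $r\ge1$. If $\beta-r\alpha_i$ is the bottom of the $\alpha_i$-string through $\beta$, then $e_i^{(r)}e_{\beta-r\alpha_i}=\pm e_\beta$, so $e_i^{(r)}x_\beta\ne0$. Therefore $r=0$. ∎

Call a relevant root $\beta$ of height $n$ *attained* if the image of $\operatorname{im}\mathcal G\cap\Gamma^n$ in this direct sum contains $\nabla(\nu-\beta)$. If every relevant root is attained, then $\mathcal G$ is onto.

**Lemma 3.2.** *A relevant root $\beta$ is attained if there are $j\in J$ and $m\in\nabla(\omega_j)$ of weight $\omega_j-\beta$ such that*
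$$e_i^{(r)}m=0\ \text{ for all } i \text{ and all } r>\lambda_i,\qquad \mathrm{ev}(e_\beta m)\neq0.\tag{2}$$

*Proof.* The product $m'=m\,v_{\mu-\omega_j}\in\nabla(\mu)$ also satisfies (2). By (F4) there is a $U^+$-map $\nabla(\lambda)^*\to\nabla(\mu)$ sending $\mathrm{ev}$ to $m'$. Equivalently, there is a maximal vector $t\in A$ of weight $\nu-\beta$ with $(\mathrm{ev}\otimes1)t=m'$.

By (F3), $A$ has a filtration $A=A^0\supset A^1\supset\cdots$ in which $A^n/A^{n+1}$ is a direct sum of modules $\nabla(\kappa)$ with $\operatorname{ht}(\nu-\kappa)=n$. The submodule $A^1$ is the kernel of multiplication, which is the domain of $\mathcal G$.

If $\operatorname{ht}\beta'<n$, then $\nu-\beta'$ is not a weight of $A^n$, so $\operatorname{Hom}_G(A^n,\nabla(\nu-\beta'))=0$. By Lemma 3.1, $\mathcal G(A^n)\subset\Gamma^n$.

Now take $n=\operatorname{ht}\beta$. Then $t\in A^n$, and its class lies in the summand $\nabla(\nu-\beta)^{\oplus c}$ of $A^n/A^{n+1}$. For weight reasons, $\mathcal G$ maps this summand into the summand $\nabla(\nu-\beta)$ of Lemma 3.1. This map is nonzero by (1). It is onto because $\operatorname{End}\nabla(\nu-\beta)=k$. ∎

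**Proposition 3.3.** *Under the hypotheses of Theorem A, every relevant root $\beta$ is attained, except possibly when $p=5$, $G=E_8$, $P=P_i$ with $i\in\{4,5\}$, and $\alpha_i$ has coefficient $5$ in $\beta$.*

*Proof.* Let $q_i$ be the largest $q$ with $\beta-q\alpha_i\in R^+\cup\{0\}$. Then $q_i=0$ for $i\notin J$. For any highest weight vector $v$, we have $e_i^{(r)}f_\beta v=0$ when $r>q_i$.

*Case 1: all $q_i\le1$.* The vector $m=f_\beta v_{\omega_j}$ satisfies (2) whenever $j\in J$ and $\langle\omega_j,\beta^\vee\rangle\ne0$ in $k$.

The coefficients of a coroot have greatest common divisor 1, so such a $j$ exists when $P=B$. They are at most 2 in classical types, at most 4 outside $E_8$, and at most 6 in $E_8$. So the only problem is $p=5$ in type $E_8$.

A root of $E_8$ with a coefficient 5 has full support, and $\theta=(2,3,4,6,5,4,3,2)$. So if no suitable $j$ exists, then $J\subset\{4,5\}$. The four roots with $\alpha_5$-coefficient 5 have $\alpha_4$-coefficient 6. This leaves exactly the stated exceptions.

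*Case 2: some $q_i\ge2$.* Then $i\in J$. The index $i$ is unique, and the possibilities are as follows.

| Type | $\beta$ | $i$ |
|---|---|---|
| $B_n$ | $\varepsilon_l+\varepsilon_n$, $l<n$ | $n$ |
| $C_n$ | $2\varepsilon_l$, $l<n$ | $l$ |
| $F_4$ | $0120,\ 1120,\ 1242$ | $3$ |
| $F_4$ | $0122,\ 1122,\ 1222$ | $4$ |
| $G_2$ | $21,\ 31$ | $1$ |

Suppose first that $\beta\ne21,\,1242$. Then $\langle\omega_i,\beta^\vee\rangle=1$, and $\beta-q_i\alpha_i$ does not involve $\alpha_i$. Hence $m=f_\beta v_{\omega_i}$ is killed by $e_i^{(r)}$ for all $r\ge q_i$. This proves (2) when $q_i=2$. For $\beta=31$ we have $q_1=3$, and dominance of $\nu-\beta$ gives $\lambda_1+\mu_1\ge3$. By symmetry we may assume from the outset that $\lambda_1\ge\mu_1$. Then $\lambda_1\ge2$, and (2) holds.

Suppose $\beta=21=\omega_1$. Since $\mathcal O(1)$ is very ample on $G_2/P_1$, some $m$ of weight zero in the 7-dimensional module $\nabla(\omega_1)$ has $\mathrm{ev}(e_\beta m)\neq0$. The relations in (2) hold for weight reasons.

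Finally, suppose $\beta=1242$. Take $\Sigma=\{\alpha_3,\alpha_3+\alpha_4\}$ if $p\notin\{2,3\}$. Otherwise $P=B$, and we take $\Sigma=\{\alpha_3\}$. Put $s=|\Sigma|$, $v=v_{\omega_3}$ and
$$m=(2+2s)f_\beta v-\sum_{\alpha\in\Sigma}f_\alpha e_\alpha f_\beta v .$$
This vector is defined over $\mathbb Z$, so we may check the relations in characteristic zero.

For the subalgebra $\mathfrak{sl}_{s+1}$ determined by $\Sigma$, the vector $v$ is highest in the standard module $Y$, and $f_\beta$ is lowest in $S^2Y^*$. The module $S^2Y^*\otimes Y$ is the sum of $Y^*$ and the Cartan product. By the Casimir formula, $\sum_{\Sigma} f_\alpha e_\alpha$ acts on the two components of $f_\beta\otimes v$ by $s$ and $2+2s$ respectively. So $m$ is the image of a lowest vector of $Y^*$. Thus $e_3^2m=0$, and $e_4m=0$ when $s=2$.

Moreover, $m$ is a combination of $f_\beta v$ and the vectors $f_{\beta-\alpha}f_\alpha v$. Inspecting root strings gives $e_1m=e_2m=0$, and $e_4^2m=0$ when $s=1$. Lastly,
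$$\mathrm{ev}(e_\beta m)=(2+2s)\langle\omega_3,\beta^\vee\rangle-\sum_{\alpha\in\Sigma}\langle\omega_3,(\beta-\alpha)^\vee\rangle=2(2+2s)-3s=4+s.$$
This is nonzero in $k$ by the choice of $\Sigma$. ∎

## 4. Tools for the exceptional groups

In types $E_7$ and $E_8$ we have $\nabla(\eta)^*=\Delta(\eta)$.

**Trace maps.** Let $M$ be a standard Levi subgroup, and let $\eta,\eta',\kappa$ be dominant, with $\kappa$ a character of $M$. Suppose that $F=\nabla_M(\eta)$ is minuscule of dimension $r$ and that $\nabla_M(\eta')=F^*\otimes k_\kappa$. The trace $F\otimes F^*\to k$ induces a $G$-map
$$\tau:\nabla(\eta)\otimes\nabla(\eta')\to\nabla(\kappa).$$
Its transpose sends $v_\kappa$ to $\sum_{l=1}^r\pm a_l\otimes b_l$, where the $a_l$ and $b_l$ are extremal vectors with weights running through $W_M\eta$ and $W_M\eta'$. In particular $\tau\neq0$. If $p\nmid r$, the trace splits, so $\tau$ is onto by (F2).

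From now until §7, let $G=E_8$. We use the following trace maps.

| Map | Nodes of $M$ | $\eta,\ \eta'$ | $\kappa$ | $r$ |
|---|---|---|---|---|
| $\tau_1$ | $1,3,4,\dots,8$ | $\omega_1,\ \omega_8$ | $\omega_2$ | 8 |
| $\tau_2$ | $1,\dots,5$ | $\omega_1,\ \omega_1$ | $\omega_6$ | 10 |
| $\tau_3$ | $1,\dots,4$ | $\omega_1,\ \omega_2$ | $\omega_5$ | 5 |
| $\wedge$ ($n=2,3,4$) | $10-n,\dots,8$ | $\omega_{10-n},\ \omega_8$ | $\omega_{9-n}$ | $n$ |

The module $\mathfrak g=\nabla(\omega_8)$ is simple. It carries a nondegenerate invariant form $(\,,)$, normalized so that roots have norm 2. Iterating $\wedge$ gives maps
$$\pi_n:\Lambda^n\mathfrak g\to\nabla(\omega_{9-n})\qquad(n=2,3,4),$$
which are onto for $n<p$.

Identify $\mathfrak g^*$ with $\mathfrak g$, and let $d$ be the Chevalley–Eilenberg differential on $\Lambda\mathfrak g$. We use the standard character identities
$$\begin{aligned}
S^2\mathfrak g&=\chi(2\omega_8)+\chi(\omega_1)+1,\qquad\quad \Lambda^2\mathfrak g=\chi(\omega_7)+\chi(\omega_8),\\
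\Lambda^3\mathfrak g&=\chi(\omega_6)+\chi(\omega_7)+\chi(2\omega_8)+\chi(\omega_1)+1,\\
\chi(\omega_8)\chi(\omega_7)&=\chi(\omega_7+\omega_8)+\sum_{\eta\in\Xi}\chi(\eta),
\end{aligned}\tag{3}$$
where $\Xi=\{\omega_6,\ \omega_1+\omega_8,\ \omega_2,\ \omega_7,\ 2\omega_8,\ \omega_1,\ \omega_8\}$.

For odd $p$, the submodule $d\mathfrak g\cong\mathfrak g$ lies in $\ker\pi_2$. Comparing dimensions gives
$$\Lambda^2\mathfrak g/d\mathfrak g\cong\nabla(\omega_7).\tag{4}$$

The Casimir element acts on $\nabla(\eta)$ and $\Delta(\eta)$ by $c(\eta)=(\eta,\eta+2\rho)$. We need these values.

| $\eta$ | $\omega_8$ | $\omega_1$ | $\omega_7$ | $2\omega_8$ | $\omega_6$ | $\omega_7+\omega_8$ | $\omega_1+\omega_7$ | $\omega_6+\omega_8$ |
|---|---|---|---|---|---|---|---|---|
| $c(\eta)$ | 60 | 96 | 120 | 124 | 180 | 186 | 224 | 248 |

**Levels.** This paragraph also applies to $E_7$. Let $P=P_i$ and $\omega=\omega_i$. Grade $\mathfrak g=\bigoplus\mathfrak g_n$ by the coefficient of $\alpha_i$, called the *level*. Then $\mathfrak p=\mathfrak g_{\le0}$, $\mathfrak l=\mathfrak g_0$ and $N=\mathfrak g_{<0}$.

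For $n\ge1$, the roots of level $n$ form one $W_L$-orbit [ABS]. Let $\beta_n$ be the lowest of them. Then $\mathfrak g_{-n}=\nabla_L(-\beta_n)$. The weight $\omega-\beta_n$ is dominant for $n\ge2$, while $(\omega-\beta_1)_i=-1$.

For a $P$-module $Z$, write $Z(a)$ for the associated bundle twisted by $\mathcal O(a)$. By (F1),
$$H^1(\mathfrak g_{\le-n}(1))=0\qquad(n\ge1).\tag{5}$$

## 5. The two remaining cases in characteristic 5

Let $p=5$ and $i\in\{4,5\}$. We must show that $\beta_5$ is attained. Since $\mathcal G((s\otimes s')t)=ss'\mathcal G(t)$ and multiplication is surjective, we may take $\lambda=\mu=\omega$.

**Lemma 5.1.** *The root $\beta_5$ is attained if the Lie bracket induces a surjection*
$$H^0(\mathfrak l(1))\otimes H^0(\mathfrak g_{-5}(1))\to H^0(\mathfrak g_{-5}(2))=\nabla(2\omega-\beta_5).\tag{6}$$

*Proof.* By (5), sections on the left lift to $D\in H^0(\mathfrak p(1))$ and $\sigma\in H^0(\mathfrak g_{\le-5}(1))$. View these as equivariant functions on $G$, and define $t\in A$ by
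$$t(g,g')=\big(\operatorname{Ad}(g)D(g),\operatorname{Ad}(g')\sigma(g')\big).$$
Since $\mathfrak p\perp\mathfrak g_{<0}$, the section $t$ vanishes on the diagonal. For the same reason, its derivative at $(g,g)$ along $g'=g(1+\epsilon z)$ is
$$(D(g),[z,\sigma(g)])=([\sigma(g),D(g)],z).$$
So $\mathcal G(t)=\pm[D,\sigma]$. This section lies in $H^0(\mathfrak g_{\le-5}(2))\subset\Gamma^{\operatorname{ht}\beta_5}$, and its image in Lemma 3.1 is given by (6). ∎

**The case $P_4$.** The subalgebra $\mathfrak s=\mathfrak{sl}_2$ of $\alpha_2$ is an $L$-submodule of $\mathfrak l$, and $\mathfrak s(1)=\mathcal E(2\omega_2)$. Every root of level 5 pairs to $\pm1$ with $\alpha_2^\vee$. So the Casimir element of $\mathfrak s$ acts on $\mathfrak g_{-5}$ by $3/2\ne0$. Hence the bracket $\mathfrak s\otimes\mathfrak g_{-5}\to\mathfrak g_{-5}$ is a split surjection of $L$-modules. By (F2), the map (6) is onto.

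**The case $P_5$.** Here $\beta_5=\omega_5-\omega_6$. The four roots of level 5 are orthogonal to $\alpha_1,\dots,\alpha_4$ and have $\alpha_1$-coefficient 2.

Let $F=\nabla_L(\omega_1)$. Define an $L$-map $\varrho:\operatorname{End}F\to\mathfrak l$ by $(\varrho(T),y)=\operatorname{tr}_F(Ty)$. It sends off-diagonal matrix units to root vectors of the $A_4$ factor, which commute with $\mathfrak g_{-5}$. It sends diagonal matrix units to the weights of $F$, which act on $\mathfrak g_{-5}$ by $-2$. Thus $\varrho(T)$ acts on $\mathfrak g_{-5}$ by $-2\operatorname{tr}T$.

Since $(\operatorname{End}F)(1)=\mathcal E(\omega_1)\otimes\mathcal E(\omega_2)$, the image of (6) contains $(\operatorname{im}\tau_3)\cdot\nabla(\omega_6)$. The next proposition therefore completes the proof of Theorem A.

**Proposition 5.2.** *In characteristic 5, the map $\tau_3$ is onto.*

*Proof. Step 1: $\operatorname{im}\tau_3$ contains $(\operatorname{im}\tau_2)\wedge\mathfrak g$.* Compare the following two maps $\nabla(\omega_1)^{\otimes2}\otimes\mathfrak g\to\nabla(\omega_5)$:
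$$\begin{aligned}\phi(a,a',y)&=\tau_3(a\otimes\tau_1(a'\otimes y))+\tau_3(a'\otimes\tau_1(a\otimes y)),\\ \phi'(a,a',y)&=\tau_2(a\otimes a')\wedge y.\end{aligned}$$
By (F5), each is determined by the coefficient of $e_\theta$ in the image of $v_{\omega_5}$ under its transpose. This coefficient is invariant under the group $SL_5$ on the nodes $1,\dots,4$.

Let $a_1,\dots,a_5\in\Delta(\omega_1)$ be extremal vectors with weights in $W(A_4)\omega_1$. Let $a_l'$ be extremal of weight $\omega_5-\theta-\operatorname{wt}a_l$. The weights of $a_l$ and $a'_l$ pair with $\omega_5$ to 8 and 7 respectively, so these ten vectors are independent. Write $\flat$ for the exchange of tensor factors. By the formulas for the transposes of $\tau_3$ and $\tau_1$, the coefficient for $\phi$ is
$$z+z^\flat,\qquad z=\sum_l\pm a_l\otimes a_l'.$$

Put $w=s_8s_7s_6$. Then $w\omega_6=\omega_5-\theta$, and $w$ fixes each $\operatorname{wt}a_l$. The coefficient for $\phi'$ is the $w$-translate of $\tau_2^*(v_{\omega_6})$, which is the invariant symmetric tensor of the 10-dimensional orthogonal module. So it equals $z'+z'^\flat$, with $z'$ in the span of the $a_l\otimes a_l'$.

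The group $W(A_4)$ permutes these five terms transitively, so invariance forces $z'\in kz$. Hence $\phi'\in k\phi$, which proves Step 1.

*Step 2: the radical of $\Delta(\omega_6)$ is killed by $d$.* Embed $\Delta(\omega_6)$ in $\Lambda^3\mathfrak g$ by $\pi_3^*$. Let $K$ be the generalized kernel of the Casimir element on $\ker\pi_3$. Every map $\Delta(\omega_6)\to\nabla(\omega_6)$ kills the radical, and $c(\omega_6)=0$ in $k$. Thus $\operatorname{rad}\Delta(\omega_6)\subset K$. By (3) and the Casimir table, $K$ has character $\chi(\omega_7)+1$.

We have $d(e_\theta\wedge e_{\theta-\alpha_8})\ne0$, as one sees from the terms not involving $e_\theta$. So by (4), $d\Lambda^2\mathfrak g\cong\nabla(\omega_7)$. This submodule lies in $K$, and so does the closed invariant 3-form $\xi=([\cdot,\cdot],\cdot)$. By dimension,
$$K=d\Lambda^2\mathfrak g\oplus k\xi\cong\nabla(\omega_7)\oplus k,\qquad\text{and hence}\qquad dK=0.$$

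*Step 3.* Let $Q\subset\Delta(\omega_5)\subset\Lambda^4\mathfrak g^*$ be the annihilator of $\operatorname{im}\tau_3$. Take $u\in Q$ and $y\in\mathfrak g$. The contraction $\iota_yu$ lies in $\Delta(\omega_6)$. By Step 1 it kills $\operatorname{im}\tau_2$, which contains the socle of $\nabla(\omega_6)$. Therefore $\iota_yu\in\operatorname{rad}\Delta(\omega_6)\subset K$.

Cartan's formula now gives $y\cdot u=\iota_y\,du$. For dual bases $y_a,y^a$, Koszul's formula gives
$$2\,du=\sum_a y^a\wedge(y_a\cdot u)=\sum_a y^a\wedge\iota_{y_a}du=5\,du=0 .$$
So $\mathfrak g$ kills $Q$, and all weights of $Q$ are divisible by 5. The weights of $\Lambda^4\mathfrak g$ have norm at most $32<50$. Hence $Q$ has only the weight zero, and $G$ acts trivially on it.

It follows that $y\mapsto\iota_yu$ is a $G$-map $\mathfrak g\to\nabla(\omega_7)\oplus k$. Such a map is zero, so $u=0$. ∎

## 6. The counterexample in characteristic 3

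Let $p=3$, $X=E_8/P_7$ and $\lambda=\mu=\omega_7$. We show that $\Gamma$ has a trivial quotient, while $\operatorname{im}\mathcal G$ has none.

**The image has no trivial quotient.** Exchanging the factors of $X\times X$ acts by $-1$ on $\mathcal I/\mathcal I^2$, so $\mathcal G$ kills symmetric tensors. Thus $\operatorname{im}\mathcal G$ is a quotient of $\Lambda^2\nabla(\omega_7)$, and hence of $\Lambda^2(\Lambda^2\mathfrak g)$.

The latter module is a summand of $\mathfrak g^{\otimes4}$, so it has a Weyl filtration. By (F3), the dimension of $\operatorname{Hom}_G(\Lambda^2(\Lambda^2\mathfrak g),k)$ is the same as in characteristic zero. There, $\Lambda^2\mathfrak g$ is a sum of two non-isomorphic orthogonal simple modules, so it has no invariant alternating form. The dimension is therefore zero.

**Lemma 6.1.** *The module $\nabla(\omega_7+\omega_8)$ has a trivial quotient.*

*Proof.* The composite of $d:\mathfrak g\to\Lambda^2\mathfrak g$ with the bracket is $\pm\frac12c(\omega_8)=\pm30=0$. By (4), the bracket induces a surjection $\nabla(\omega_7)\to\mathfrak g$. Hence $\mathfrak g\otimes\nabla(\omega_7)$ has a trivial quotient, and so does some factor of its good filtration. By (3), it suffices to exclude the factors $\nabla(\eta)$ with $\eta\in\Xi$.

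Since $3\nmid248$, the trivial module splits off $S^2\mathfrak g$. The Casimir element splits the complement into summands with characters $\chi(2\omega_8)$ and $\chi(\omega_1)$. Each has both a good filtration and a Weyl filtration, and is therefore simple. So $\nabla(2\omega_8)$, $S=\nabla(\omega_1)$ and $\mathfrak g$ are simple and nontrivial.

The module $\nabla(\omega_7)$ is a quotient of $\Lambda^2\mathfrak g$, which has no trivial quotient.

The modules $\nabla(\omega_1+\omega_8)$ and $\nabla(\omega_2)$ are quotients of $S\otimes\mathfrak g$, by multiplication and by $\tau_1$. Here $\operatorname{Hom}_G(S\otimes\mathfrak g,k)=\operatorname{Hom}_G(S,\mathfrak g)=0$.

Finally, $\tau_2:S\otimes S\to\nabla(\omega_6)$ is onto and kills the invariant line. The invariant functional on $S\otimes S$ is unique up to a scalar. It does not kill that line, since $3\nmid3875=\dim S$. So it does not descend to $\nabla(\omega_6)$. ∎

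**The target has a trivial quotient.** For $P_7$ there are three levels, with
$$\beta_1=\alpha_7,\qquad\beta_2=\omega_7-\omega_1,\qquad\beta_3=\omega_7-\omega_8 .$$
By (F1), $\Gamma$ has a filtration with factors $\nabla(\omega_6+\omega_8)$, $\nabla(\omega_1+\omega_7)$ and $\nabla(\omega_7+\omega_8)$. Their Casimir eigenvalues are $248,\ 224,\ 186$, that is, $2,\ 2,\ 0$ modulo 3.

Thus $\nabla(\omega_7+\omega_8)$ is a direct summand of $\Gamma$. By Lemma 6.1, $\Gamma$ has a trivial quotient. Hence $\mathcal G$ is not onto. ∎

## 7. The counterexample in characteristic 2

Let $p=2$, $G=E_7$, $P=P_2$, $\lambda=\mu=\omega_2$ and $\kappa=\omega_2+\omega_7$. Then $L$ has type $A_6$, $\theta=\omega_1$, and $\mathfrak g=\Delta(\theta)$. There are two levels, and $\beta:=\beta_2=\omega_2-\omega_7$.

Let $V=\Delta(\omega_7)$, the minuscule module of dimension 56. Since signs are irrelevant, we denote its standard basis vectors by their weights. Let $D=\Delta(2\omega_7)\subset V\otimes V$. This submodule contains $a\otimes a$ for every weight $a$.

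The trace construction for $L$ gives a map $\Delta(\omega_2)\to V\otimes\mathfrak g$, $v_{\omega_2}\mapsto\sum_{l=1}^7a_l\otimes b_l$, with $a_1=\omega_7$. Consider the composite
$$j:\Delta(\kappa)\hookrightarrow V\otimes\Delta(\omega_2)\to V\otimes V\otimes\mathfrak g\to\big((V\otimes V)/D\big)\otimes\mathfrak g.$$
Lemma 7.1 shows that surjectivity of $\mathcal G$ would make $j$ injective. Lemmas 7.2 and 7.3 produce a nonzero vector in $\ker j$. Together they complete the proof of Theorem B.

**Lemma 7.1.** *If $\mathcal G$ is onto, then $j$ is injective.*

*Proof.* Write $\nabla(\omega_2)=\bigoplus H_n$, where $H_n$ consists of the weights $\omega_2-\gamma$ with $\gamma$ of level $n$. On the big cell, the elements of $H_n$ are polynomials of level $n$ in the root coordinates. In particular, taking the differential at $x$ is injective on $H_1$.

We have $A=\operatorname{ind}_P^G(k_{\omega_2}\otimes\nabla(\omega_2))$. It follows that any $t$ with $\mathcal G(t)\in H^0(\mathfrak g_{-2}(2))=\nabla(\kappa)$ is a section of $H_{\ge2}(1)$. So if $\mathcal G$ is onto, the differential $H_2\to\mathfrak g_{-2}\otimes k_{\omega_2}$ induces a surjection
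$$H^0(H_2(1))\to\nabla(\kappa).\tag{7}$$

In characteristic zero, $H_2$ embeds in $(S^2\mathfrak g_{-1}\oplus\mathfrak g_{-2})\otimes k_{\omega_2}$. The module $S^2\mathfrak g_{-1}=S^2(\Lambda^3k^7)$ has two constituents. Their highest weights are $-2\alpha_2$ and $-\gamma$, where $\gamma=2\alpha_2+\alpha_3+2\alpha_4+\alpha_5$. The weight $\omega_2-2\alpha_2$ does not occur in $\nabla(\omega_2)$. So by (F3), the only possible factors in a good filtration of $H_2$ are $\nabla_L(\omega_2-\gamma)$ and $\nabla_L(\omega_2-\beta)$, each at most once. The second has the smaller weight.

The vector $y=f_\beta v_{\omega_2}$ is fixed by $U^+\cap L$. It is nonzero, since $\mathrm{ev}(e_{\beta-\alpha_2}e_2y)=1$. It therefore generates the simple submodule $\nabla_L(\omega_2-\beta)$. Its differential is $\mathrm{ev}(e_\beta y)=2=0$. Hence (7) factors through $\nabla(2\omega_2-\gamma)=\nabla(\omega_1+\omega_6)$.

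Dualizing, we obtain an injection
$$\Delta(\kappa)\hookrightarrow\Delta(\omega_1+\omega_6)\subset\Delta(\omega_6)\otimes\mathfrak g\subset\big((V\otimes V)/D\big)\otimes\mathfrak g.$$
The last inclusion comes from the Weyl filtration of $V\otimes V$, whose weights are $2\omega_7>\omega_6>\omega_1>0$.

The weight $\kappa$ lies in the top level of the target. As a module for $SL_7$, that level is $\Lambda^2E\otimes E^*$, where $E=\langle a_1,\dots,a_7\rangle$. By (F3), it contains only one line of maximal vectors of weight $\kappa$. Since $j(v_\kappa)=\sum_{l\ge2}(a_1\wedge a_l)\otimes b_l\ne0$, the injection is a scalar multiple of $j$. ∎

**Lemma 7.2.** *The module $\Delta(\kappa)$ contains a maximal vector of weight $\theta$.*

*Proof.* Let $\pi:V\otimes\Delta(\omega_2)\to V$ take the coefficient of $v_{\omega_2}$. It commutes with $f_\gamma$ for every positive root $\gamma$.

Suppose $z\in\Delta(\kappa)$ is a maximal vector of weight $\eta$, and $\pi(z)$ is the basis vector $a=\eta-\omega_2$. Let $M$ be the derived group of a standard Levi subgroup, of type $A_5$, $D_5$ or $D_6$, with highest root $\vartheta$. Assume that $\eta$ restricts to $\vartheta$ on $M$ and that $(a,\vartheta)=1$. Let $h\in\operatorname{Lie}M$ be a central element of the Cartan subalgebra with $a(h)=1$.

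Since $\operatorname{Lie}M=\Delta_M(\vartheta)$, there is an $M$-map $\psi:\operatorname{Lie}M\to\Delta(\kappa)$ with $\psi(e_\vartheta)=z$. The vector $z'=\psi(h)$ has weight $\eta-\vartheta$. It is fixed by $M$. It is also fixed by the positive root groups outside $M$, because the whole $M$-span of $z$ is. So it is $U^+$-fixed.

Let $\gamma$ be a root of $M$ with $(\gamma,\vartheta)=1$. Then $h_\gamma=[f_\gamma,[f_{\vartheta-\gamma},e_\vartheta]]$, so $\pi\psi(h_\gamma)=f_\gamma f_{\vartheta-\gamma}a$. This is the basis vector $a-\vartheta$ if $(a,\gamma)=0$, and it is zero if $(a,\gamma)=1$. In both cases its coefficient is $(\vartheta-a)(h_\gamma)$.

These $h_\gamma$ span the Cartan subalgebra of $\operatorname{Lie}M$, and $\vartheta(h)=0$. Hence $\pi(z')$ is the basis vector $a-\vartheta$. In particular $z'\neq0$.

Starting from $z=v_\kappa$, apply this step three times.

| $\eta$ | Nodes of $M$ | $h$ | $a$ | $\eta-\vartheta$ |
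|---|---|---|---|---|
| $\omega_2+\omega_7$ | $2,4,5,6,7$ | $h_2+h_5+h_7$ | $\omega_7$ | $\omega_3$ |
| $\omega_3$ | $1,\dots,5$ | $h_2+h_5$ | $\omega_3-\omega_2$ | $\omega_6$ |
| $\omega_6$ | $2,\dots,7$ | $h_2+h_3$ | $\omega_6-\omega_2$ | $\omega_1$ |

The result is a maximal vector of weight $\omega_1=\theta$. ∎

**Lemma 7.3.** *Every maximal vector $z\in V\otimes V\otimes\mathfrak g$ of weight $\theta$ lies in $D\otimes\mathfrak g$.*

*Proof.* The only weights of $\mathfrak g^{U^+}$ are $\theta$ and $0$. Let $z_\theta\otimes e_\theta$ and $z_0\in V\otimes V\otimes\mathfrak t$ be the corresponding components of $z$. Applying (F5) modulo $D$, it suffices to show that $z_\theta\in D$ and $z_0\in D\otimes\mathfrak t$.

The vector $z$ is fixed by the subgroup of type $D_6$ on the nodes $2,\dots,7$. Its Weyl group $W'$ has three orbits $O_1,O_0,O_{-1}$ on the weights of $V$, distinguished by the value of $(a,\theta)$. Therefore
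$$z_\theta=\sum_a c_{(a,\theta)}\,a\otimes(-a),\qquad z_0=\sum_{a\in O_1}a\otimes(\theta-a)\otimes t_a,$$
with scalars $c_1,c_0,c_{-1}$ and a $W'$-equivariant family $t_a\in\mathfrak t$.

For $a=\omega_7$, the element $t_a$ is fixed by $s_2,\dots,s_6$, so it is killed by $\alpha_2,\dots,\alpha_6$. The only linear relation among the simple roots on $\mathfrak t$ is $\alpha_2+\alpha_5+\alpha_7=0$. Thus $t_a$ lies in a plane, which is spanned by $h_\theta$ and the central element $h_2+h_5+h_7$. This plane is fixed pointwise by $W'$ and killed by $\theta$. So $t_a$ is independent of $a$, and $\theta(t_a)=0$.

The $e_\theta$-coefficient of the equation $e_\theta z=0$ now reads $e_\theta z_\theta=0$. This gives $c_1=c_{-1}$.

Choose seven mutually orthogonal roots, one of them $\theta$. Each weight of $V$ has the form $a=\frac12(\gamma_1+\gamma_2+\gamma_3)$, where the $\gamma_l$ are three of these roots up to sign. Then
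$$e_{-\gamma_1}e_{-\gamma_2}e_{-\gamma_3}(a\otimes a)=\sum_b b\otimes(-b)\in D,$$
where $b$ runs over the cube $\frac12(\pm\gamma_1\pm\gamma_2\pm\gamma_3)$. Both $O_0$ and $O_1\cup O_{-1}$ are disjoint unions of such cubes. Hence $z_\theta\in D$.

For $a\in O_1$ we may take $\gamma_3=\theta$. Then
$$e_{-\gamma_1}e_{-\gamma_2}(a\otimes a)=\sum_b b\otimes(\theta-b)\in D,$$
where $b$ runs over the square $\frac12(\theta\pm\gamma_1\pm\gamma_2)$. The set $O_1$ is a disjoint union of such squares. Hence $z_0\in D\otimes\mathfrak t$. ∎
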